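\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}

\title{Conformal Invariance of Periodic Ising Models\\ with Couplings of Arbitrary Sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Ising models on bi-periodic planar graphs with arbitrary real couplings. These include dimer models on Fisher graphs with arbitrary positive weights. We prove that whenever the spectral curve meets the unit torus, the mixed spin and energy correlations in any bounded simply connected domain with free boundary converge to the conformally covariant limits of the critical square lattice. Frustration of any strength is allowed, and the couplings along the boundary may be chosen arbitrarily.
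\end{abstract}

\section{Introduction}

The subject of this paper is the scaling limit of the zero-field Ising model on a bi-periodic planar graph, when the couplings may have either sign. Such a model has a characteristic polynomial $P(z,w)$, defined in Section 2, and a \textbf{spectral curve} $P=0$. The free energy is analytic in the couplings as long as the curve avoids the unit torus $\mathbb T^2$. We call the model \textbf{critical} when the curve meets $\mathbb T^2$.

Our starting point is the theorem of Li \cite{li1}. For a periodic ferromagnet on $\mathbb Z^2$, the curve is Harnack and meets $\mathbb T^2$ in at most one real node. This node locates the critical temperature \cite{li2,cd}. Universality predicts much more: at such a node, every model should have the same conformally invariant limit as the square lattice.

Let $G$ be a connected, locally finite planar graph, invariant under a lattice $\Lambda$ of translations. We assume that its faces are bounded and that it has no loops and no vertices of degree one. Let $J_e\in\mathbb R$ be $\Lambda$-periodic couplings; zero is allowed. For any finitely supported couplings, $\langle\cdot\rangle$ denotes the Ising measure with weight $\exp\sum_{e=vv'}J_e\sigma_v\sigma_{v'}$.

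Let $\Omega\subset\mathbb C$ be a bounded simply connected domain. A \textbf{discretization} of $\Omega$ consists, for each mesh $\delta\to0$, of a cofinite set $O^\delta$ of \textbf{outside vertices} and couplings $J^\delta$, such that for some constant $K_0$:
\begin{enumerate}
\item $\delta O^\delta\to\mathbb C\setminus\Omega$ in Hausdorff distance, and any two outside vertices are joined by a chain of outside vertices in which consecutive ones share a face;
\item $J^\delta_e=0$ if $e$ has an endpoint in $O^\delta$, $J_e^\delta=J_e$ if $e$ is at distance more than $K_0$ from $O^\delta$, and $|J^\delta_e|\le K_0$ for all $e$.
\end{enumerate}
This is the free boundary condition, with arbitrary couplings in a boundary layer. For instance, $O^\delta$ may consist of the vertices of all closed faces meeting $\delta^{-1}(\mathbb C\setminus\Omega)$. For $e=vv'$ the \textbf{energy} is $\epsilon_e=\sigma_v\sigma_{v'}-\bar\sigma_e$, where $\bar\sigma_e$ is the bulk value of $\langle\sigma_v\sigma_{v'}\rangle$, given in Section 5.4.

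For the critical square lattice, and discretizations by simply connected lattice polygons, Chelkak, Hongler and Izyurov \cite[Theorems 1.1 and 1.2]{chi} proved that
\begin{equation}\label{square}
\delta^{-n/8-l}\langle\sigma_{v_1}\cdots\sigma_{v_n}\epsilon_{e_1}\cdots\epsilon_{e_l}\rangle\longrightarrow C_\sigma^nC_\epsilon^l\,\mathcal C_\Omega(a_1,\dots,a_n;b_1,\dots,b_l)
\end{equation}
when $n$ is even and $\delta v_i\to a_i$, $\delta e_j\to b_j$ are distinct points of $\Omega$. The function $\mathcal C_\Omega$ is explicit, and positive when $l=0$. It is conformally covariant, with exponent $1/8$ at each $a_i$ and $1$ at each $b_j$.

For ferromagnets, conformal invariance has been extended to isoradial graphs \cite{cs,cim}. On bi-periodic graphs it was proved for FK interfaces by Chelkak \cite{ch}, and for spin correlations and the energy density by Mahfouf \cite{m1,m2}. Interactions of either sign have been treated as small perturbations of the square lattice \cite{agg,oai}. These methods do not reach frustrated models in general. Such models have no FKG inequality and no positive random-cluster representation, and their spectral curves need not be Harnack (see \cite{gl,tr}). We prove the following theorem.

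\begin{theorem}\label{main}
Let $(G,J)$ be critical, with couplings of arbitrary sign. After a linear change of the embedding of $G$, there are numbers $m_v\ge0$, $\kappa_e\in\mathbb R$ and positive functions $\varrho_v(\delta)=\delta^{1/8+o(1)}$, periodic in $v$ and $e$, with $m\not\equiv0$ and $\kappa\not\equiv0$, for which the following holds. Take any discretization of a bounded simply connected domain $\Omega$, any even $n\ge0$ and any $l\ge0$. Let $v_i$ and $e_j$ lie in fixed translation classes, and let $\delta v_i\to a_i$, $\delta e_j\to b_j$ be distinct points of $\Omega$. Then
\[
\frac{\pm\langle\sigma_{v_1}\cdots\sigma_{v_n}\epsilon_{e_1}\cdots\epsilon_{e_l}\rangle}{\delta^l\,\varrho_{v_1}(\delta)\cdots\varrho_{v_n}(\delta)}\longrightarrow\prod_{i}m_{v_i}\prod_{j}\kappa_{e_j}\cdot\mathcal C_\Omega(a_1,\dots,a_n;b_1,\dots,b_l),
\]
where $\pm$ is the sign of $\langle\sigma_{v_1}\cdots\sigma_{v_n}\rangle$.
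\end{theorem}

The sign must be factored out, since it changes under gauge transformations. We use free boundary conditions because a frustrated model has no canonical plus boundary. We make no claim about interfaces.

The \textbf{Fisher graph} of \cite{li1} is obtained from the honeycomb lattice by expanding its vertices into triangles. Any positive weights on it are gauge equivalent to weights $1$ on the triangles and $e^{2J_e}$ on the remaining edges $e^*$, where $e$ is the dual edge of the triangular lattice and $J_e\in\mathbb R$. Declaring $e^*$ occupied when the spins at the ends of $e$ agree turns the Ising measure into the dimer measure. The case $n=0$ therefore gives:

\begin{corollary}
Consider a critical periodic Fisher graph with arbitrary positive weights, and the dimer measure induced by a discretization of $\Omega$. With $p_e=(1+\bar\sigma_e)/2$,
\[
\delta^{-l}\,\mathbb E\prod_{j=1}^l\big(1_{\{e_j^*\ \mathrm{occupied}\}}-p_{e_j}\big)\longrightarrow2^{-l}\prod_j\kappa_{e_j}\cdot\mathcal C_\Omega(\emptyset;b_1,\dots,b_l).
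\]
\end{corollary}

We use the Kadanoff--Ceva fermions \cite{kc} and Smirnov's primitive $H$ of the square of a fermion \cite{sm,cs}. The limiting boundary value problem is that of \cite{hs,chi}, and the use of approximate harmonicity of $H$ near the boundary follows \cite{ch}. For ferromagnets $H$ obeys both a maximum and a minimum principle, and boundary estimates come from crossing probabilities or from sub- and superharmonicity. With frustration only the minimum principle survives. The main new step is to turn it into a Harnack inequality, which then replaces all correlation inequalities.

The paper is organized as follows. Section 2 recalls the fermionic formulas. Section 3 proves the minimum principle and describes the node. Section 4 proves the Harnack inequality. Section 5 treats the boundary and proves Theorem \ref{main}.

\section{Background}

A \textbf{corner} $c$ is the angle between two consecutive edges at a vertex $v(c)$, and lies in a face $f(c)$. Turning counterclockwise around $v(c)$, it leads from an edge $c^-$ to an edge $c^+$. The corners are thus the oriented edges of the medial graph, and each edge of $G$ has two incoming and two outgoing corners. We identify edges with their midpoints, and put $z_c=c^+$ and $\Delta_c=c^+-c^-$.

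Let $s_e=1/\cosh2J_e>0$ and $t_e=\tanh2J_e$. Define a matrix $U$ by
\[
U(c,d)=\begin{cases}\pm s_e&\text{if }d^+=c^-=e,\ v(c)=v(d),\\ \pm t_e&\text{if }d^+=c^-=e,\ v(c)\ne v(d),\\0&\text{otherwise.}\end{cases}
\]
The signs have product $-1$ along the cycle of corners around every vertex, face and edge of $G$. A fundamental domain contains an even number of these cycles, so the signs can be chosen periodic. The $2\times2$ block of $U$ at each edge is orthogonal. This is the network form \cite{mc} of the propagation equation \cite{cck}.

On functions $\psi(c)e^{ik\cdot z_c}$ with $\psi$ periodic, $U$ acts by the unitary matrix $U(k)=\operatorname{diag}(e^{-ik\cdot\Delta_c})\,U(0)$. The \textbf{characteristic polynomial} is $P(z,w)=\det(1-U(k))$, where $z,w$ are the multipliers of $e^{ik\cdot x}$ along a basis of $\Lambda$. Up to a constant factor and the signs of $z,w$, it is the usual Kac--Ward or Fisher polynomial.

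A real function $X$ on corners is a \textbf{solution} at an edge $e$ if $X=UX$ on the two corners leaving $e$. A \textbf{gauge transformation} replaces $J_{vv'}$ by $\tau_v\tau_{v'}J_{vv'}$ and $X(c)$ by $\tau_{v(c)}X(c)$, with $\tau_v=\pm1$; it maps solutions to solutions. If $X,Y$ are solutions, orthogonality says that the current $XY$ on the medial graph is divergence free. So on a simply connected region there is a function $H_{X,Y}$ on vertices and faces, unique up to a constant, with
\[
H_{X,Y}(f(c))-H_{X,Y}(v(c))=X(c)Y(c).
\]
We write $H_X=H_{X,X}$. Unless a face is mentioned, we consider $H$ on vertices only, and extend it to the plane by its value at a nearest vertex.

For a finitely supported function $\chi$ on edges put $\nabla\chi(c)=\chi(c^+)-\chi(c^-)$. Orthogonality gives $\sum_c\nabla\chi\,XY=\sum_c\chi(c^-)(UX\,UY-XY)$. In particular, if $(1-U)X=1_d$ and $Y$ is a solution on the support of $\chi$, then
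\begin{equation}\label{green}
\sum_c\nabla\chi(c)X(c)Y(c)=-\chi(d^-)Y(d).
\end{equation}

Now let $J$ be any real couplings supported in a finite box, with partition function $Z(J)$. For a union $\gamma$ of dual paths (\textbf{cuts}), let $J^\gamma$ be obtained by reversing the sign of the coupling at each crossing. We use the Kac--Ward and Wick formulas in the following form; see \cite[Section 3]{cck}. First,
\begin{equation}\label{kw}
\det(1-U)=\mathrm{const}\cdot Z(J)^2\Big/\prod_e\cosh2J_e,
\end{equation}
where the constant depends only on the box. Hence $\Gamma=(1-U)^{-1}$ exists, and $\Gamma+\Gamma^T=1$ by orthogonality. Second, let $c_1,\dots,c_n$ be distinct corners, $n$ even, and let $\gamma$ join their faces in pairs. Then
\begin{equation}\label{wick}
\Pf\big[(2\Gamma-1)(c_i,c_j)\big]=\pm\frac{Z(J^\gamma)}{Z(J)}\langle\sigma_{v(c_1)}\cdots\sigma_{v(c_n)}\rangle_{J^\gamma},
\end{equation}
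with a sign independent of $J$. Both identities are analytic in the couplings, so they hold for all real couplings.

The column $X=\Gamma(\cdot,d)$ is a solution except at $d^-$. Since $X(d)=\frac12=-(UX)(d)$, the current $X^2$ is divergence free there too. So $H_X$ is globally defined.

Below, positive constants $C,c$ may depend on $G$, $J$ and $K_0$.

\section{Graph on a Torus}

\subsection{Minimum Principle}

\begin{lemma}\label{drop}
Let $X$ be a solution at all edges incident to $v$, for real couplings bounded by a given constant. Then for each corner $c$ at $v$,
\[
X(c)^2\le C\max_{v'\sim v}\big(H_X(v)-H_X(v')\big)_+.
\]
\end{lemma}

\begin{proof}
Let $D$ denote the maximum. For an edge $e=vv'$, let $c_1,c_2$ be its incoming and outgoing corners at $v$, and $c_3$ its incoming corner at $v'$. Since $c_2$ and $c_3$ lie in the same face,
\[
X(c_3)^2-X(c_2)^2=H_X(v)-H_X(v')\le D.
\]
Put $y=X(c_2)$ and $x=\pm X(c_1)$, with the sign of $U(c_2,c_1)$. The equation at $e$ gives $|y-s_ex|\le|y|+\sqrt D$. If $s_e|x|>2\sqrt D$, it follows that $y$ has the sign of $x$ and $|y|>s_e|x|/4$. If $|X(c)|/\sqrt D$ were too large, we could iterate this once around $v$. The product of the signs is $-1$, so $X(c)$ would have the opposite sign to itself.
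\end{proof}

Suppose that $u=H_X+\mathrm{const}$ is nonnegative at $v$ and its neighbours. If $c$ lies at $v$ in a face containing the edge $vv'$, then $u(v')\le u(v)+X(c)^2$. Hence
\begin{equation}\label{micro}
X(c)^2\le Cu(v),\qquad u(v')\le Cu(v)\qquad(v(c)=v,\ v'\sim v).
\end{equation}
In particular we have the \textbf{minimum principle}: if $H_X$ has a local minimum at $v$, then $X$ vanishes at the corners of $v$, and $H_X(v')=H_X(v)$ for all $v'\sim v$.

\subsection{Spectral Curve}

The next proposition is the nodal property assumed in \cite{ksw}, for the models considered here. Its normalization of the embedding is the analogue of the canonical s-embedding of \cite{ch}.

\begin{proposition}\label{node}
If $(G,J)$ is critical, the spectral curve meets $\mathbb T^2$ at one point, which is real. Choose the signs in $U$ so that this point is $(1,1)$. Then the periodic solutions form a two-dimensional space $\{Y_\alpha=\Re(\alpha F):\alpha\in\mathbb C\}$. The periodic function $F$ and an orientation-preserving linear change of the embedding can be chosen so that
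\begin{equation}\label{slope}
H_{Y_\alpha,Y_{\alpha'}}(z)=\Im(\alpha\alpha'z)+O(|\alpha\alpha'|).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the real span of the real and imaginary parts of all complex solutions $\psi e^{ik\cdot z}$ with $k\in\mathbb R^2$. For $X\in\mathcal V$ put $j(X)=\sum_c\Delta_c\,\overline{X^2}(c)$. Here the sum is over a fundamental domain, and the bar is the mean over translates. The increments of $H_X$ are trigonometric polynomials in the lattice position, so $H_X$ is a linear function plus a trigonometric polynomial. By Stokes' formula, $j(X)$ is the gradient of the linear part, rotated by $+\pi/2$ and multiplied by the area of a fundamental domain.

\emph{If $X\neq0$ then $j(X)\ne0$.} Otherwise $H_X$ is a trigonometric polynomial. For some limit $X'\ne0$ of translates of $X$, the function $H_{X'}$ then attains its infimum. The minimum principle gives $X'=0$, a contradiction.

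\emph{There are nonzero $X_1,\dots,X_N\in\mathcal V$ with $\sum j(X_i)=0$.} A unit vector $\psi\in\ker(1-U(k))$ has velocity $\sum\Delta_c|\psi(c)|^2$. This is the sum of the values of $j$ on the real and imaginary parts of $\psi e^{ik\cdot z}$. The velocities form a nonempty compact set, and it suffices to show that $0$ is in its convex hull. If not, some period $k'$ of the momentum torus has positive scalar product with all velocities. Follow the eigenvalues $e^{i\lambda_r}$ of $U(k+tk')$ analytically along a closed loop through a zero $k$ of $P$. Whenever $\lambda_r\in2\pi\mathbb Z$, its derivative is minus the scalar product of $k'$ with a velocity, so it is negative. But $\sum_c\Delta_c=0$, so $\det U(k)$ is constant, and the net number of passages through $1$ is zero. This is a contradiction.

The image of a sphere in dimension at least three under two real quadratic forms is convex \cite{br}. The two claims therefore force $\dim\mathcal V\le2$. The tensor $\sum X_i\otimes X_i$ cannot have rank one, by the first claim. So it equals $F_1\otimes F_1+F_2\otimes F_2$ for a basis of $\mathcal V$, and $j(F_1)+j(F_2)=0$.

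With $F=F_1+iF_2$, the vector $j(\Re(\alpha F))$ is thus a real-linear function of $\alpha^2$. This function is invertible by the first claim. Translations preserve $j$, so they act on $\mathcal V$ by $\pm1$. This proves the first two assertions. A linear change of the embedding gives (\ref{slope}), and replacing $F$ by $\bar F$ if necessary fixes the orientation.
\end{proof}

We use this embedding from now on. By (\ref{slope}), the compression of $1-U(k)$ to $\ker(1-U(0))$ is $ik\cdot j+O(|k|^2)$, and the quadratic form $k\cdot j$ has determinant $-c|k|^2$. So $P\sim\mathrm{const}\,|k|^2$ near $k=0$. For the critical square lattice $P$ is proportional to $2-\cos k_1-\cos k_2$, and our embedding is similar to the usual one.

\section{Graph in the Plane}

In this section the couplings are periodic and critical, until Section 4.3.

\subsection{Analytic Properties}

For a continuous function $\phi$, we write $X^\delta\to\phi$ if
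\[
X^\delta(c)-\Re\big(\phi(\delta z_c)F(c)\big)\to0
\]
locally uniformly in $\delta z_c$. The limit is unique, because the values of $F$ span $\mathbb C$ over $\mathbb R$. Let $X^\delta\to\phi$ and $Y^\delta\to\phi'$, and let $\chi$ be smooth and evaluated at $\delta e$. Summing over fundamental domains and using (\ref{slope}) gives
\begin{equation}\label{average}
\delta\sum_c\nabla\chi(c)X^\delta(c)Y^\delta(c)\longrightarrow\int\Im(\phi\phi'\,dz)\wedge d\chi.
\end{equation}

Let $\Gamma_0$ be the Fourier transform of $(1-U(k))^{-1}$. It satisfies $(1-U)\Gamma_0=1$.

\begin{lemma}\label{fullplane}
$\displaystyle\Gamma_0(c,d)=-\frac1{2\pi}\Re\frac{F(c)F(d)}{z_c-z_d}+O(|z_c-z_d|^{-2})$.
\end{lemma}

\begin{proof}
Take the Schur complement at $k=0$. Then $(1-U(k))^{-1}$ is the sum of a smooth homogeneous function of degree $-1$, with range in $\ker(1-U(0))$, and a remainder whose derivatives of order $r$ are $O(|k|^{-r})$. By dyadic decomposition, the remainder has Fourier coefficients $O(|z|^{-2})$. Thus
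\[
\Gamma_0(c,d)=\Re\big(\phi_d(z_c-z_d)F(c)\big)+O(|z_c-z_d|^{-2}),
\]
with $\phi_d$ smooth and homogeneous of degree $-1$. Apply (\ref{green}) and (\ref{average}) with $Y=Y_\alpha$. Functions $\chi$ supported away from $0$ show that $\phi_d\,dz$ is closed, so $\phi_d=\eta/z$. A function $\chi$ equal to $1$ near $0$ gives $2\pi\Re(\alpha\eta)=-\Re(\alpha F(d))$ for all $\alpha$.
\end{proof}

\begin{lemma}\label{interior}
Let $X$ be a solution in $B(x,r)$, with $|X|\le A$ outside $B(x,0.9r)$. There is a holomorphic function $\phi$ on $B(x,0.9r)$ with $|\phi|\le CA$ such that, in this disc,
\[
X(c)=\Re(\phi(z_c)F(c))+O(A/r),\qquad H_X(y)-H_X(x)=\Im\int_x^y\phi^2dz+O(A^2\sqrt r).
\]
\end{lemma}

\begin{proof}
Take a smooth cutoff $\chi$ that passes from $1$ to $0$ between the radii $0.95r$ and $0.99r$. By (\ref{green}), $X(d)=-\sum_c\nabla\chi(c)\Gamma_0(c,d)X(c)$. Lemma \ref{fullplane} gives the first formula, with $|\phi'|\le CA/r$. For the second, cut a path from $x$ to $y$ into pieces of length $\sqrt r$. On each piece replace $\phi$ by a constant and use (\ref{slope}). Each piece contributes an error $O(A^2)$.
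\end{proof}

Hence locally bounded solutions $X^\delta$ have subsequential limits $\phi$, these limits are holomorphic, and $\delta H_{X^\delta}$ converges to $h=\Im\int\phi^2dz$ up to additive constants.

\subsection{Harnack Inequality}

We begin with an observation.

\medskip\noindent$(*)$ \emph{Let $\theta\to0$ along a sequence, and let $X^\theta$ be solutions in $B(x_\theta,R_\theta)$ with $\theta R_\theta\to\infty$ and $u^\theta=H_{X^\theta}+\mathrm{const}\ge0$. It is impossible that $u^\theta(x_\theta)\le C$, that $(X^\theta)^2\le C\theta e^{C\theta|z-x_\theta|}$ throughout, and that $(X^\theta)^2=\theta$ at some corner of $x_\theta$.}
\medskip

Indeed, at mesh $\theta$ a subsequence of $\theta^{-1/2}X^\theta$ would converge to an entire function $\phi$ with $\phi(0)\ne0$. Then $\Im\int\phi^2dz$ would be harmonic, nonconstant and bounded below.

\begin{lemma}\label{liouville}
If $X$ is a solution in the whole plane and $H_X$ is bounded below, then $X=0$.
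\end{lemma}

\begin{proof}
Suppose that $X\neq0$, and take $u=H_X+\mathrm{const}>0$. By (\ref{micro}), $g=\log u$ is Lipschitz with a constant independent of $X$, and $X^2\le Cu$. Fix a vertex $v_0$.

\emph{Step 1: subexponential growth is impossible.} Suppose $\limsup_{x\to\infty}g(x)/|x|\le0$. For small $\theta$, choose a corner maximizing $X(c)^2e^{-\theta|z_c|}$, and call its vertex $x_\theta$. Rescale $X$, and $u$ with it, so that $X^2=\theta$ at this corner. Then $X(c)^2\le C\theta e^{\theta(|z_c|-|x_\theta|)}$ for all $c$, and $u(v_0)\to0$. Summing $X^2$ along a straight path from $v_0$ gives $u(x_\theta)\le C$. This contradicts $(*)$.

\emph{Step 2: a stationary solution with exponential growth.} The pairs $(X,u)$ as above with $u(v_0)=1$ form a compact set. The lattice $\Lambda$ acts on it continuously, by translating and renormalizing. By Step 1, in some basis direction of $\Lambda$ there are segments of length $N\to\infty$ along which $g$ increases by at least $cN$. Averaging over $N\times\sqrt N$ boxes around them gives an invariant measure with nonzero mean increment of $g$. Take an ergodic component with this property, and let $\xi\cdot\omega$ be the mean of $g(v_0+\omega)-g(v_0)$. Then $\xi\ne0$.

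For each $\omega\in\Lambda$, the Birkhoff limits of $g(v_0+t\omega)/t$ as $t\to\pm\infty$ are translation invariant, because $g$ is Lipschitz. So they equal $\xi\cdot\omega$. Consequently $g(x)=\xi\cdot x+o(|x|)$ almost surely.

Choose a basis $\omega,\omega'$ of $\Lambda$ with $\lambda=\xi\cdot\omega\ge|\xi\cdot\omega'|$. Call $x\in v_0+\Lambda$ \emph{good} if
\begin{equation}\label{good}
|g(x+t\omega)-g(x)-\lambda t|\le\lambda|t|/10+M\qquad\text{for all }t\in\mathbb Z.
\end{equation}
By the ergodic theorem, the other points have density at most any prescribed $\theta>0$ once $M$ is large. Fix such an $M$ and a typical sample.

For large $R$, the box $\{v_0+t\omega+t'\omega':|t|\le4R,\ |t'|\le R\}$ has two rows whose indices $t'$ differ by at least $R$, and in which all but a fraction $5\theta$ of the points are good. Along each row, $g$ crosses $[-2\lambda R,2\lambda R]$ in steps bounded by a constant $L$. Every level in this interval, outside a set of measure $CL\theta R$, is within $L$ of the value of $g$ at a good point of the row. If $\theta$ is small, the two rows therefore contain good points $x^\pm$ with $|g(x^+)-g(x^-)|\le2L$.

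\emph{Step 3: trapping a minimum.} Move the origin to the midpoint of $x^\pm$, rotate so that $\xi$ is real and positive, and rename $R=|x^+-x^-|/2$. Rescale $X$ so that $u(x^+)=1$. Then $x^\pm=\pm iR+o(R)$, and
\begin{equation}\label{linear}
g(z)=\xi\Re z+o(R)\qquad\text{for }z=O(R).
\end{equation}
Let $Q$ be the parallelogram bounded by the lines $x^\pm+\mathbb R\omega$ and $\Re z=\pm R/2$. By Lemma \ref{fullplane}, a combination $Y$ of two columns of $\Gamma_0$ with poles near the point $R$ is a solution around $Q$ with
\[
|Y|\le C,\qquad H_Y(z)=R\,h(z/R)+o(R),\qquad h(\zeta)=\Re\frac1{\zeta-1}.
\]
On $\{\Re\zeta\le0\}$ the function $h$ has the unique minimum $h(0)=-1$. So there are $\nu>0$ and $\zeta_0\in(-1/2,0)$ such that $h(\zeta_0)\le-1+\nu$, while $h\ge-1+3\nu$ on the part of $\partial Q/R$ where $\Re\zeta\le o(1)$.

Normalize $W=H_{X,Y}$ to vanish at $z_0=\zeta_0R$, and consider
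\[
H_{X+Y}=u+2W+H_Y.
\]
Its value at $z_0$ is at most $(-1+\nu+o(1))R$. We bound it below at the vertices along $\partial Q$, using that the increments of $W$ are $O(\sqrt u)$.

On the left side of $Q$, both $u$ and $W$ are exponentially small by (\ref{linear}). So $H_{X+Y}\ge(-1+3\nu-o(1))R$ there.

On the right side, $u=e^{\xi R/2+o(R)}$ and $|W|\le e^{\xi R/4+o(R)}$. So $H_{X+Y}>0$ there.

Near $x^\pm+t\omega$, we sum the increments of $W$ along the line from the left. By (\ref{good}), $|W|\le C$ for $t\le0$, while
\[
|W|\le Ce^{0.55\lambda t},\qquad u\ge ce^{0.9\lambda t}\qquad\text{for }t\ge0.
\]
Thus $u+2W\ge-C$ on both lines, and $u+2W\ge R^2$ once $t\ge C\log R$. So $H_{X+Y}\ge(-1+3\nu-o(1))R$ on these two sides as well.

For large $R$, $H_{X+Y}$ is therefore smaller at $z_0$ than anywhere along $\partial Q$. This contradicts the minimum principle.
\end{proof}

\begin{proposition}[Harnack inequality]\label{harnack}
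Let $X$ be a solution in $B(v,r)$, $r\ge C$, and let $u=H_X+\mathrm{const}\ge0$ there. Then in $B(v,0.9r)$,
\[
X^2\le Cu(v)/r,\qquad C^{-1}u(v)\le u\le Cu(v).
\]
\end{proposition}

\begin{proof}
We use a rescaling argument in the style of \cite{za}. We may assume $u>0$. Put $q(x)=\max_{v(c)=x}X(c)^2/u(x)$, and let $\rho(x)=r-C_0-|x-v|$, where $C_0$ exceeds the edge lengths. For neighbours $x,x'$ we have $\log u(x')-\log u(x)\le q(x)$. So it suffices to bound $\max\rho q$.

Suppose that this maximum tends to infinity along a sequence of examples. Let $x$ be a maximizer, put $\theta=q(x)$, and normalize $u(x)=1$. Then $\theta\le C$ by (\ref{micro}), $\theta\rho(x)\to\infty$, and $q\le2\theta$ in $B(x,\rho(x)/2)$. Hence $X^2\le C\theta e^{C\theta|z-x|}$ in $B(x,\rho(x)/3)$. If $\theta\to0$ along a subsequence, this contradicts $(*)$. Otherwise a pointwise limit of translates contradicts Lemma \ref{liouville}.
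\end{proof}

\subsection{A Single Vortex}

A \textbf{vortex} at a face $f$ is obtained by reversing the periodic couplings along a cut from $f$ to infinity. In a disc avoiding $f$, these couplings are gauge equivalent to the periodic ones. So the results above apply locally. Limits $\phi$ now change sign around the vortex, while $H$ remains single valued. We place $f$ at the origin.

\begin{lemma}\label{vortex}
There are a solution $\Psi_f$ with a vortex at $f$, and signs $\varsigma_\delta$, with the following property. Let $X^\delta$ be solutions with a vortex at $f$ in $\{\delta|z|<20r\}$, uniformly bounded on $\{r\le\delta|z|<20r\}$. Then $(X^\delta)^2\le C/(\delta(1+|z|))$. Every subsequential limit has the form
\begin{equation}\label{branch}
\phi(z)=\beta e^{-i\pi/4}z^{-1/2}+O(|z|^{1/2}),\qquad\beta\in\mathbb R,
\end{equation}
and along that subsequence $\sqrt\delta X^\delta(c)-\varsigma_\delta\beta\Psi_f(c)\to0$ for each fixed $c$. If $\beta\ne0$ for some such sequence, then $\Psi_f\ne0$, and $\Psi_f$ spans the space $\mathcal V_f$ of solutions in the plane, with a vortex at $f$, that are $O(|z|^{-1/2})$.
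\end{lemma}

\begin{proof}
First, any limit that is $O(|z|^{-1/2})$ has the form (\ref{branch}). Indeed, let $\beta'$ be its leading coefficient. Since $h$ is single valued, $\beta'^2$ is imaginary, and $h=\Im(\beta'^2)\log|z|+O(1)$. The minimum principle holds at every vertex, so $h$ is bounded below near $0$. Thus $\Im\beta'^2\le0$.

For a solution $X$, let $\bar H(\rho)$ be the mean of $H_X$ on the circle of radius $\rho$, and put
\[
\Phi(\rho)=\frac{\bar H(\rho)-\bar H(2\rho)}{\log2},\qquad N(\rho)=\max_{\rho/2\le|z_c|\le8\rho}|z_c|X(c)^2.
\]
By Lemma \ref{interior}, $H_X$ is within $C\rho^{-1/2}N(\rho)$ of a harmonic function on each disc of radius $\rho/10$ centred in $\rho\le|z|\le4\rho$. A radial mollification at scale $\rho/100$ thus changes it by $O(\rho^{-1/2}N(\rho))$ and has Laplacian $O(\rho^{-5/2}N(\rho))$. It follows that, for large $\rho$,
\begin{equation}\label{flux}
|\Phi(\rho')-\Phi(\rho)|\le C\rho^{-1/2}N(\rho)\qquad(\rho\le\rho'\le2\rho).
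\end{equation}

For $X\in\mathcal V_f$, the limit $\Phi_\infty(X)=\lim_{\rho\to\infty}\Phi(\rho)$ therefore exists. Every subsequential limit of $\delta^{-1/2}X$ equals $\beta e^{-i\pi/4}z^{-1/2}$ with $\beta^2=\Phi_\infty(X)$.

We claim that $\Phi_\infty(X)=0$ implies $X=0$. In this case $N(\rho)\to0$, and (\ref{flux}) gives $|\Phi(\rho)|\le C\rho^{-1/2}\sup_{\rho'\ge\rho}N(\rho')$. So $H_X$ has a limit at infinity, which we take to be $0$. By the minimum principle $H_X\ge0$, and Proposition \ref{harnack} gives $N(\rho)\le C\bar H(\rho)$. Summing $\Phi$ over dyadic scales, we see that $T(\rho)=\sup_{\rho'\ge\rho}\bar H(\rho')$ satisfies $T(\rho)\le C\rho^{-1/2}T(\rho)$. Hence $H_X$ vanishes far away, and $X=0$ by the minimum principle.

Along a common subsequence, $\beta$ is linear in $X$. So $\dim\mathcal V_f\le1$. Let $\Psi_f$ be a generator with $\Phi_\infty=1$, or $0$ if $\mathcal V_f=0$.

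We now prove the bound on $X^\delta$. Suppose that $S=\max\delta(1+|z|)(X^\delta)^2\to\infty$, with the maximum attained at radius $\rho_\delta$. Put $X'=(\delta/S)^{1/2}X^\delta$. For $X'$ we have $N\le1$ and $\Phi(2r/\delta)\to0$. Hence $|\Phi(\rho)|\le C\rho^{-1/2}+o(1)$ by (\ref{flux}). Along a subsequence, one of three cases occurs.
\begin{enumerate}
\item $\rho_\delta$ is bounded. Then $X'$ converges to a nonzero element of $\mathcal V_f$ with $\Phi_\infty=0$.
\item $1\ll\rho_\delta\ll1/\delta$. Then rescaling at $\rho_\delta$ gives a nonzero limit $\beta e^{-i\pi/4}z^{-1/2}$ with $\beta^2=0$.
\item $\rho_\delta\asymp1/\delta$. Then $\delta^{-1/2}X'$ has a nonzero holomorphic limit that vanishes on an annulus.
\end{enumerate}
All three are impossible, which proves the bound and (\ref{branch}).

By (\ref{flux}), every pointwise limit of $\sqrt\delta X^\delta$ lies in $\mathcal V_f$ and has $\Phi_\infty=\beta^2$. So it vanishes exactly when $\beta=0$. If $\Psi_f\ne0$, choose $\varsigma_\delta$ so that $\varsigma_\delta\delta^{-1/2}\Psi_f\to e^{-i\pi/4}z^{-1/2}$. Then apply the case $\beta=0$ to $X^\delta-\varsigma_\delta\beta\delta^{-1/2}\Psi_f$.
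\end{proof}

\section{Graph in a Domain}

Fix a discretization of $\Omega$, and faces $f_1,\dots,f_n$ in fixed translation classes, with $\delta f_i\to a_i$ distinct points of $\Omega$. Here $n\ge0$ may be odd. We put vortices at these faces by reversing $J^\delta$ along cuts joining them in pairs. If $n$ is odd, one cut ends at a face containing an outside vertex. Different choices of cuts are gauge equivalent. We let the cuts follow fixed arcs, so that limits $\phi$ are single valued off the arcs and change sign across them.

Let $\Gamma$ be the resulting inverse matrix. Its columns $X=\Gamma(\cdot,d)$, for $d$ in the bulk, vanish at the corners of outside vertices. So $H_X$ is constant on $O^\delta$, and we normalize it to be $0$ there.

\subsection{Boundary Estimate}

\begin{lemma}\label{boundary}
There is $\nu\in(0,1)$ such that if $o\in O^\delta$ and $B(o,R)$ stays away from $d$ and the $f_i$, then
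\[
|H_X(x)|\le C\Big(\frac{1+|x-o|}R\Big)^\nu\max_{B(o,R)}|H_X|\qquad(x\in B(o,R)).
\]
\end{lemma}

\begin{proof}
Let $M_\pm(R)$ be the maximum of $\pm H_X$ over $B(o,R)$. We show that, for a large constant $K$ and all large $R$,
\begin{equation}\label{iterate}
M_-(R/K)\le(1-c)M_-(R),\qquad M_+(R/K)\le\tfrac12M_+(R)+CM_-(R).
\end{equation}
The lemma follows by iteration.

Put $M_\pm=M_\pm(R)$ and $u=H_X+M_-\ge0$. Let $D(x)$ be the distance from $x$ to $O^\delta$, let $D_0$ be a large constant, and take $x\in B(o,R/2)$. Since $u=M_-$ on $O^\delta$, (\ref{micro}) gives
\begin{equation}\label{layer}
C(D_0)^{-1}M_-\le u(x)\le C(D_0)M_-\qquad\text{if }D(x)<D_0.
\end{equation}
This holds whatever the couplings in the boundary layer are. If $D(x)\ge D_0$ and $x\in B(o,R/4)$, Proposition \ref{harnack} and Lemma \ref{interior} give
\begin{equation}\label{mean}
\Big|u(x)-\operatorname*{mean}_{\partial B(x,D(x)/2)}u\Big|\le C_1D(x)^{-1/2}u(x).
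\end{equation}

Start a Brownian motion at $x_0\in B(o,R/K)$, and let $x_{k+1}$ be its next exit point from $B(x_k,D(x_k)/2)$. Stop at the first index $\tau$ with $D(x_\tau)<D_0$ or $x_\tau\notin B(o,R/4)$. Let $\mathcal O$ be the union of the closed faces containing an outside vertex. It is connected and unbounded, and the motion has not hit it before we stop. By Beurling's estimate, $x_\tau\notin B(o,R/4)$ has probability at most $CK^{-1/2}$.

From any point with $D\le2^{j+2}$, the motion hits $\mathcal O$ within time $4^j$ with probability at least $c$. So the expected time spent in $\{D\le2^{j+2}\}$ before hitting $\mathcal O$ is at most $C4^j$. A step starting in $\{2^j\le D<2^{j+1}\}$ spends expected time at least $c4^j$ in that set. The expected number of such steps is thus bounded, and
\[
\Sigma=\sum_{k<\tau}C_1D(x_k)^{-1/2}\quad\text{satisfies}\quad\mathbb E\Sigma\le CD_0^{-1/2}.
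\]
By (\ref{mean}) and optional stopping,
\[
\mathbb E\big[e^{-\Sigma}u(x_\tau)\big]\le u(x_0)\le\mathbb Eu(x_\tau)+(M_++M_-)\,\mathbb E\Sigma.
\]
For $D_0$ and $K$ large, (\ref{layer}) now gives $cM_-\le u(x_0)\le CM_-+\frac12(M_++M_-)$. This is (\ref{iterate}).
\end{proof}

\subsection{Limit of the Inverse Matrix}

Let $\varphi$ be a conformal map from the unit disc onto $\Omega$. Write $\tilde\phi=(\phi\circ\varphi)\sqrt{\varphi'}$, and let $\tau$ be the counterclockwise unit tangent to the circle.

\begin{proposition}\label{limit}
Let $d$ lie in a fixed translation class, with $\delta z_d\to w\in\Omega\setminus\{a_1,\dots,a_n\}$. Put $\eta=-F(d)/2\pi$. Then $\delta^{-1}\Gamma(\cdot,d)\to\phi$, where $\phi$ is the unique two-valued holomorphic function on $\Omega\setminus\{w,a_1,\dots,a_n\}$, branching at the $a_i$, such that:
\begin{enumerate}
\item $\phi=\eta/(z-w)+O(1)$ at $w$;
\item $\phi$ has the form (\ref{branch}) at each $a_i$, with some $\beta_i\in\mathbb R$;
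\item $\tilde\phi$ extends continuously to the circle, with $\tilde\phi^2\tau\le0$.
\end{enumerate}
Near $w$, $\delta^{-1}(\Gamma-\Gamma_0)(\cdot,d)\to\phi-\eta/(z-w)$. Moreover $\Psi_f\ne0$ for every face $f$.
\end{proposition}

\begin{proof}
The difference of two functions satisfying 1--3 has no pole and satisfies 2 and 3. For it, $\oint\tilde\phi^2dz$ is nonpositive by 3, and equals $2\pi\sum\beta_i^2$ by residues. So the difference vanishes. It remains to show that subsequential limits exist and satisfy 1--3.

\emph{Step 1: compactness.} Let $X=\delta^{-1}\Gamma(\cdot,d)$. Let $M$ be the maximum of $|\delta H_X|$ outside small fixed discs around the marked points. Suppose that $M\to\infty$, and consider $X/\sqrt M$. It is locally bounded outside these discs, by Proposition \ref{harnack}. Inside them it is controlled by Lemma \ref{vortex} near $a_i$, and by Lemma \ref{interior} applied to $X-\delta^{-1}\Gamma_0(\cdot,d)$ near $w$. So it has a subsequential limit with no pole at $w$.

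By Lemma \ref{boundary}, the corresponding function $h$ tends to $0$ at $\partial\Omega$, and the maximum $M$ is attained in a fixed compact subset of $\Omega$. Hence $h\ne0$. It is harmonic except for singularities $-\beta_i^2\log|z-a_i|$, so $h>0$ in $\Omega$. Thus, for small $\delta$, $H_X>0$ along a Jordan curve surrounding all the marked points. But $H_X=0$ on $O^\delta$, so the minimum of $H_X$ outside this curve is attained away from the curve. This contradicts the minimum principle.

So $M$ is bounded. The same estimates now show that subsequential limits $\phi$ exist and satisfy 1, 2 and the statement about $\Gamma-\Gamma_0$. Also $h\to0$ at $\partial\Omega$. By reflection, $\tilde\phi^2$ extends analytically across the circle, and $\tilde\phi^2\tau$ is real there. We must determine its sign.

\emph{Step 2: all limits have the same sign.} Let $X\to\phi$ and $X'\to\phi'$ along the same subsequence, with the same discretization but possibly different vortices and poles. Choose a simple arc $T\subset\Omega$ through all their marked points, ending in a straight segment to a point $p\in\partial\Omega$. After gauge transformations, all cuts lie on one dual path which follows $T$, visits the faces of the poles and vortices, and stops at the first face containing an outside vertex.

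The current $XX'$ is divergence free except at edges of the earlier faces of this path. These edges are connected in the medial graph through the corners of those faces, and the total divergence is zero. So we can modify the current on those corners to make it divergence free. It still vanishes at the corners of outside vertices. We obtain a function $W$ which vanishes on $O^\delta$, and is a version of $H_{X,X'}$ away from $T$.

Let $D$ be the distance to $O^\delta$. Near the boundary, Lemma \ref{boundary}, Proposition \ref{harnack} and Lemma \ref{drop} give $X^2+X'^2\le C(\delta(1+D))^{\nu-1}$. Summing along a segment to the nearest outside vertex gives $|\delta W|\le C(\delta(1+D))^\nu$ away from $p$. Hence a branch of $\Im\int\phi\phi'dz$ on $\Omega\setminus T$ tends to $0$ at $\partial\Omega\setminus\{p\}$.

The arc $\varphi^{-1}(T)$ lands at one point of the circle, and $\varphi$ has a radial limit different from $p$ almost everywhere \cite{po}. So $\Im\int\tilde\phi\tilde\phi'dz$ vanishes almost everywhere on the circle. By continuity, $\tilde\phi\tilde\phi'\tau$ is real. If $\phi$ and $\phi'$ are nonzero, then $\tilde\phi^2\tau$ and $\tilde\phi'^2\tau$ have the same sign outside a finite set.

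\emph{Step 3: the sign is negative.} Refine the subsequence so that four more columns converge: two with no vortex, and two with a single vortex at a translate of a given face $f$. In each pair, the poles tend to the same point and the values of $\eta$ are independent over $\mathbb R$. By Step 2, all nonzero limits share one sign function on the circle. We use the same letters $w,\eta$ for the pole and residue of $\tilde\phi$.

Suppose that the sign changes at $p_1,\dots,p_{2m}$, with $m\ge1$. Every nonzero $\tilde\phi^2$ then vanishes at these points. Pass to the upper half-plane, with all $p_j$ finite, and let
\[
\phi_0=\Big(\pm\prod_j(z-p_j)\Big)^{-1/2},
\]
with the sign chosen so that $\phi_0^2$ has the common sign on $\mathbb R$. For a limit with no vortex, $\tilde\phi\phi_0$ is bounded near $\mathbb R$, real on $\mathbb R$, and $O(z^{-2})$ at infinity. The residue theorem gives $\Re(\eta\phi_0(w))=0$. This cannot hold for both values of $\eta$. So the sign is constant.

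Now take a limit with one vortex, sent to the centre of the disc, and put $\phi_0=e^{-i\pi/4}z^{-1/2}$. Then $\phi_0^2\tau=1$ on the circle, and
\[
\oint\tilde\phi\phi_0\,dz=2\pi\beta+2\pi i\eta\phi_0(w).
\]
If the common sign were positive, the integral would be real, and again $\Re(\eta\phi_0(w))=0$ for both values of $\eta$. So the sign is negative, which is condition 3. The integral is then imaginary, so $\beta=\Im(\eta\phi_0(w))$. This is nonzero for one of the two values of $\eta$, and hence $\Psi_f\ne0$.
\end{proof}

Call a quantity \textbf{universal} if it depends only on the domains, the marked points and the arcs, and not on $(G,J)$ or the discretization. By uniqueness, $\phi$ is real-linear in $\eta$. The proposition holds for all sequences of poles, so the convergence is locally uniform in $w$. Writing $\mathbf F=(\Re F,\Im F)^T$, we get
\begin{equation}\label{kernel}
\delta^{-1}\Gamma(c,d)=\mathbf F(c)^T\mathsf g(\delta z_c,\delta z_d)\mathbf F(d)+o(1),
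\end{equation}
with a universal continuous $2\times2$ kernel $\mathsf g$. A formula of the same form holds for $\Gamma-\Gamma_0$, including on the diagonal.

\subsection{Disorder Correlations}

For even $n$, the \textbf{disorder correlation} is $\mu(f_1,\dots,f_n)=Z((J^\delta)^\gamma)/Z(J^\delta)>0$, where $\gamma$ joins the $f_i$ in pairs. On the square lattice, $\delta^{-n/8}\mu\to C^n\mathcal M_\Omega(a_1,\dots,a_n)$ by \cite[Theorem 1.1]{chi}. The function $\mathcal M_\Omega$ is positive and conformally covariant with exponent $1/8$. We write $A\sim B$ for $A/B\to1$.

\begin{proposition}\label{disorder}
There are positive functions $\varrho_f(\delta)=\delta^{1/8+o(1)}$, periodic in $f$, such that
\[
\mu(f_1,\dots,f_n)\sim\varrho_{f_1}(\delta)\cdots\varrho_{f_n}(\delta)\,\mathcal M_\Omega(a_1,\dots,a_n).
\]
\end{proposition}

\begin{proof}
Let $A$ be the operation of reversing the couplings along a cut from $f_1$ to $f_2$. Let $B$ be one of two other operations:
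\begin{enumerate}
\item reversing the couplings along cuts pairing $f_3,\dots,f_n$, disjoint from the first cut;
\item replacing the discretization by that of another domain containing the first cut.
\end{enumerate}
Subscripts indicate which operations have been applied. We claim that $Z_{AB}Z/(Z_AZ_B)$ has a universal limit.

Choose a smooth $\chi$ equal to $1$ near the first cut, supported in a small neighbourhood of it on which $B$ has no effect. Let it act on corners as multiplication by $\chi(\delta c^+)$. Put $L=1-U$, $R_A=\Gamma_A-\Gamma$ and $R_B=\Gamma_B-\Gamma$. With $V=U_A-U$, we have
\[
LR_AL=V(1-\Gamma V)^{-1}=\chi LR_AL\chi.
\]
By (\ref{kw}),
\[
\Big(\frac{Z_{AB}Z}{Z_AZ_B}\Big)^2=\frac{\det(1-\Gamma_BV)}{\det(1-\Gamma V)}=\det(1-R_B\chi LR_AL\chi).
\]
Since $\chi LR_B=0=R_BL\chi$, we have $L\chi R_B\chi L=-QR_BQ$, where $Q=[L,\chi]=\nabla\chi\cdot U$. The determinant therefore equals $\det(1+QR_AQR_B)$.

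On the support of $\nabla\chi$, the columns of $R_A$ and $R_B$ are solutions, so $QR=\nabla\chi\cdot R$ for both. By (\ref{kernel}) and (\ref{average}), each trace $\tr(QR_AQR_B)^r$ has a universal limit. The matrix $QR_AQR_B$ may be restricted to $O(\delta^{-2})$ corners, where its entries are $O(\delta^2)$. By Hadamard's inequality its Fredholm series is dominated, uniformly in $\delta$. Each term of the series is a polynomial in the traces. This proves the claim.

We evaluate the universal limits on the square lattice. With $g_\Omega=\mu/\mathcal M_\Omega$, the two cases give
\[
g_\Omega(f_1,\dots,f_n)\sim g_\Omega(f_1,f_2)\,g_\Omega(f_3,\dots,f_n),\qquad g_\Omega(f_1,f_2)\sim g_{\Omega'}(f_1,f_2)\quad(\Omega\subset\Omega').
\]
So $g(f_1,f_2)$ is asymptotically independent of the domain and its discretization. It is therefore asymptotically invariant under lattice translations of size $O(1/\delta)$. The case $n=4$ gives
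\begin{equation}\label{exchange}
g(f_1,f_2)\,g(f_3,f_4)\sim g(f_1,f_3)\,g(f_2,f_4).
\end{equation}
Apply this to four translates of $f$ forming a nondegenerate parallelogram. It shows that $g$ takes asymptotically the same value on any two such pairs with nonparallel limiting differences, and hence on all pairs of translates of $f$. Call this value $\varrho_f(\delta)^2$. Applying (\ref{exchange}) with $(f_3,f_4)$ a translate of $(f_1,f_2)$ then gives $g(f_1,f_2)\sim\varrho_{f_1}\varrho_{f_2}$ for arbitrary classes. The formula follows by induction.

Finally, a discretization of $\Omega$ at mesh $\delta$ is also one of $\lambda\Omega$ at mesh $\lambda\delta$. By covariance of $\mathcal M$, we get $\varrho_f(\lambda\delta)/\varrho_f(\delta)\to\lambda^{1/8}$, locally uniformly in $\lambda$. Hence $\varrho_f(\delta)=\delta^{1/8+o(1)}$.
\end{proof}

\subsection{Proof of Theorem 1.1}

Choose a corner $c_i$ at each $v_i$, periodically, and put $f_i=f(c_i)$. Let $\gamma$ pair the $f_i$ and avoid the points $b_j$. Let $\Gamma$ be the inverse matrix for $(J^\delta)^\gamma$, and write $\psi_i=\Psi_{f_i}(c_i)$.

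Apply Lemma \ref{vortex} at $f_i$ to the columns in Proposition \ref{limit}. The coefficient $\beta_i$ is universal and real-linear in $\eta$. So, for $d$ away from the vortices,
\begin{equation}\label{one}
\delta^{-1/2}\Gamma(c_i,d)=\varsigma_i\psi_i\,\mathsf a_i(\delta z_d)^T\mathbf F(d)+o(1),
\end{equation}
with $\mathsf a_i$ universal and $\varsigma_i$ the sign given by the lemma. The left side equals $-\delta^{-1/2}\Gamma(d,c_i)$, which is a solution in $d$ near $f_{i'}$ for $i'\ne i$. A second application of the lemma gives
\begin{equation}\label{two}
\Gamma(c_i,c_{i'})=\varsigma_i\varsigma_{i'}\psi_i\psi_{i'}\,\mathsf a_{ii'}+o(1),
\end{equation}
with $\mathsf a_{ii'}$ universal.

Define $\bar\sigma_e=t_e-\frac12\tr(\partial_eU\,\Gamma_0)$, where $\partial_e$ is the derivative in $J_e$. Add $\lambda_j$ to the coupling of $e_j$, and indicate this by a subscript $\lambda$. Formula (\ref{wick}), applied to the couplings with cuts, gives
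\begin{equation}\label{generating}
\frac{\langle\sigma_{v_1}\cdots\sigma_{v_n}e^{\sum\lambda_j\epsilon_{e_j}}\rangle}{\mu(f_1,\dots,f_n)}=\pm\frac{Z_\lambda}{Z_0}\,e^{-\sum\lambda_j\bar\sigma_{e_j}}\,\Pf\big[(2\Gamma_\lambda-1)(c_i,c_{i'})\big],
\end{equation}
where $Z_\lambda$ is the partition function with cuts. We differentiate once in each $\lambda_j$ at $\lambda=0$, using
\[
\partial_e\log Z-\bar\sigma_e=-\tfrac12\tr\big(\partial_eU\,(\Gamma-\Gamma_0)\big),\qquad\partial_e\Gamma=\Gamma\,\partial_eU\,\Gamma.
\]
The first identity follows from (\ref{kw}).

We have $\partial_eU=2s_e\mathsf I_eU$, where $\mathsf I_e$ is the matrix $\pm\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on the two corners $c,c'$ leaving $e$. The factor $U$ can be dropped, because in every term it acts on a solution at $e$. Moreover
\[
\sum_{d,d'}\mathbf F(d)\,2s_e\mathsf I_e(d,d')\,\mathbf F(d')^T=\kappa'_e\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\kappa'_e=\pm2s_e\Im\big(\overline{F(c)}F(c')\big).
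\]
In each term of the derivative of (\ref{generating}), every $c_i$ occurs once and every $\mathsf I_{e_j}$ occurs once. By (\ref{kernel}), (\ref{one}) and (\ref{two}),
\[
\frac{\langle\sigma_{v_1}\cdots\sigma_{v_n}\epsilon_{e_1}\cdots\epsilon_{e_l}\rangle}{\delta^l\,\mu(f_1,\dots,f_n)}=\pm\prod_i\psi_i\prod_j\kappa'_{e_j}\cdot\mathcal U_\Omega(a;b)+o(1).
\]
Here $\mathcal U_\Omega$ is universal, and the sign does not depend on $l$ or the edges. The case $n=0$, $l=1$ also shows that $\bar\sigma_e$ is the bulk value.

We check that the lattice factors do not vanish identically. Suppose that $\Psi_f$ vanishes at all corners of $f$. Since $s_e>0$, it then vanishes at all four corners of each edge $e$ of $f$. So it remains a solution when $J_e$ is reversed, that is, when the vortex is moved across $e$. Thus it also spans $\mathcal V_{f'}$ for each adjacent face $f'$, up to gauge. Since $\Psi_f\ne0$, repeating this leads to a corner $c$ with $\Psi_{f(c)}(c)\ne0$. We choose such a corner at every vertex that has one.

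Next suppose that $\kappa'\equiv0$. Then the four values of $F$ at each edge lie on one real line through $0$. Keeping only the values of $F$ on a given line therefore produces a real periodic solution, after division by a constant. At least two lines occur. We obtain nonzero $Y_\alpha,Y_{\alpha'}$ with disjoint supports, which contradicts (\ref{slope}).

Finally we identify $\mathcal U_\Omega$ on the square lattice. By (\ref{square}) and Proposition \ref{disorder}, there are constants $C_1>0$ and $C_2\ne0$ such that $\mathcal U_\Omega(a;\emptyset)\neq0$ and
\[
\operatorname{sgn}\mathcal U_\Omega(a;\emptyset)\cdot\mathcal M_\Omega(a)\,\mathcal U_\Omega(a;b)=C_1^nC_2^l\,\mathcal C_\Omega(a;b).
\]
With Proposition \ref{disorder}, the theorem follows on setting $m_v=C_1|\Psi_{f(c)}(c)|$ and $\varrho_v=\varrho_{f(c)}$, where $c$ is the corner chosen at $v$, and $\kappa_e=C_2\kappa'_e$. \hfill$\Box$

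\begin{example}[$1\times1$ fundamental domain]\normalfont
Take the triangular lattice with couplings $J_1,J_2,J_3$ in the three directions, and put $x_i=e^{2J_i}$. The Fisher graph on the $1\times1$ torus has four dimer covers, of weights $x_1x_2x_3,x_1,x_2,x_3$. One of its four Pfaffians is $\pm(x_1x_2x_3-x_1-x_2-x_3)$. So the model is critical when
\[
x_1=x_2=x>1+\sqrt2,\qquad x_3=\frac{2x}{x^2-1}<1.
\]
Every face is then frustrated. As $x\to\infty$, the ratio $J_3/J_1$ tends to $-1$, which is the fully frustrated ratio. All vertices are translates of each other, so $m_v>0$ for every $v$. By Theorem \ref{main}, the spin correlations have the conformally covariant limit $\mathcal C_\Omega$ along this whole critical line.
\end{example}

\end{document}
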